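\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ch}{\mathcal C}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{examples}[theorem]{Examples}
\numberwithin{equation}{section}

\begin{document}
\title{Sharp Bounds for the Dunkl Kernel and the Heat Kernel\\ for Dunkl Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the size of the Dunkl kernel $K$ for every finite reflection group $G$ and every nonnegative multiplicity, up to constants which depend on these data only. For real arguments we obtain matching upper and lower bounds for $K(x,y)$, and hence for the Dunkl heat kernel, at all points. This includes the estimate for the generalized Bessel function conjectured by Graczyk and Sawyer. In the second part of the paper both arguments are arbitrary complex vectors, and we obtain matching bounds for $\max_{g\in G}|K(x,gy)|$. They cover the kernel of the Dunkl transform and the heat kernel at complex times. All estimates are uniform in both variables up to the reflecting hyperplanes.
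\end{abstract}

\section{Introduction}

Let $G$ be a finite reflection group on $\R^N$, not necessarily crystallographic. Its root system $R$ is normalized by $\ip\alpha\alpha=2$, so that the reflections in $G$ are $\sigma_\alpha x=x-\ip\alpha x\alpha$. We fix a positive subsystem $R_+$ with open chamber $\Ch$ and a $G$-invariant function $k\ge0$ on $R$, and put
\[
\gamma=\sum_{\alpha\in R_+}k(\alpha),\qquad w_k(x)=\prod_{\alpha\in R_+}|\ip\alpha x|^{2k(\alpha)} .
\]
The scalar product is extended \emph{bilinearly} to $\C^N$. The Dunkl operators \cite{Du1} are
\[
T_\xi f(x)=\partial_\xi f(x)+\sum_{\alpha\in R_+}k(\alpha)\ip\alpha\xi\,\frac{f(x)-f(\sigma_\alpha x)}{\ip\alpha x},\qquad \xi\in\R^N,
\]
and the Dunkl kernel $K(\cdot,y)$ is the analytic solution of $T_\xi f=\ip\xi y f$, $f(0)=1$. R\"osler \cite{R1} proved that the heat equation for the Dunkl Laplacian $\Delta_k$ is solved by a positive semigroup, whose kernel with respect to $w_k(y)\,dy$ is
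\begin{equation}\label{heat}
\Gamma_k(x,y,t)=\frac{M_k}{t^{\gamma+N/2}}\,e^{-(|x|^2+|y|^2)/4t}\,K\Bigl(\frac{x}{2t},y\Bigr)
\end{equation}
with a constant $M_k>0$. She also obtained $0<\Gamma_k(x,y,t)\le M_kt^{-\gamma-N/2}e^{-(|x|-|y|)^2/4t}$. Our aim is to replace these two inequalities by bounds that match.

We write $a\lesssim b$ or $a=O(b)$ for an inequality with a constant depending only on $R$ and $k$, unless another dependence is indicated, and $a\asymp b$ for $a\lesssim b\lesssim a$. Put
\[
\Omega(x,y)=\frac{|e^{\ip xy}|}{\prod_{\alpha\in R_+}\bigl(1+|\ip\alpha x\ip\alpha y|\bigr)^{k(\alpha)}},\qquad x,y\in\C^N .
\]
We regard $G$ as a graph with edges $\{g,\sigma_\alpha g\}$, $\alpha\in R_+$. For $x,y\in\overline\Ch$ and $g\in G$ let
\[
\Lambda_g(x,y)=\max\ \prod_{j=0}^{m-1}\frac1{1+\ip x{y-g_jy}}\,,
\]
where the maximum runs over all paths $g=g_0,g_1,\dots,g_m=e$ from $g$ to the identity. Each factor lies in $(0,1]$, so only the finitely many paths without repetitions matter. In the first part of this paper we prove that for $k>0$,
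\begin{equation}\label{mainreal}
K(x,gy)\asymp\Omega(x,y)\,\Lambda_g(x,y)\qquad\text{for all }x,y\in\overline\Ch,\ g\in G .
\end{equation}
By $G$-invariance this describes $K$ on all of $\R^N\times\R^N$. The assumption $k>0$ is no restriction, since the roots with $k(\alpha)>0$ form a root system with the same kernel. For complex arguments $K$ has zeros, already in rank one, so that a pointwise lower bound is impossible. In the second part we prove that for $k\ge0$,
\begin{equation}\label{maincomplex}
\max_{g\in G}|K(x,gy)|\asymp\max_{g\in G}\Omega(x,gy)\qquad\text{for all }x,y\in\C^N .
\end{equation}

Sharp bounds for $K$ at real arguments were known in rank one \cite{ABDH}, for $A_2$ by Graczyk and Sawyer \cite{GS2}, and for dihedral groups by Anker and Trojan \cite{AT}, who left the general case open. For the $G$-average of $K$, the estimate which results from \eqref{mainreal} was conjectured by Graczyk and Sawyer and proved by them in type $A$ \cite{GS1}. For general $G$, Dziuba\'nski and Hejna \cite{DH} bounded $\Gamma_k$ from both sides by sums over paths of reflections. Their upper and lower bounds have different constants $c_u<1/4<c_l$ in the Gaussian factor, so they do not match. The factor $\Lambda_g$ is modelled on their sums.

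For non-real arguments, R\"osler and de Jeu \cite{RJ} found the asymptotics of $K$ inside the chambers. Langen \cite{La} recently proved upper bounds which are uniform in one real variable, the other variable being fixed and regular. His results also cover derivatives and complex multiplicities, which we do not consider. Chang, Li, Wen and Wu \cite{CLWW} gave upper bounds for $w_k(y)^{1/2}K(ix,y)$ which remain uniform as $y$ crosses the walls. For Weyl alternants, which correspond to the $G$-average of $K$ for Weyl groups and $k=1$, upper bounds with one factor for each root are due to Li and Zhang \cite{LZ}; see that paper also for related work of Cowling--Nevo and Brumley--Marshall--Matz--Peterson.

Section 2 contains the differential system for the vector $(K(x,gy))_{g\in G}$ and an elementary lemma on the graph $G$, which explains the exponents in $\Omega$. Estimate \eqref{mainreal} is proved in Section 3. For complex arguments positivity is not available, and the system has to be decoupled to high order, although its eigenvalues $\ip x{gy}$ may collide. In Section 4 we show that only collisions along edges of the graph are harmful. This leads to \eqref{maincomplex} in Section 5. In Section 6 we return to the heat kernel.

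\section{Preliminaries}

We assume $R\ne\emptyset$ and $k>0$ unless stated otherwise. The kernel $K$ is entire on $\C^N\times\C^N$ and satisfies
\[
K(x,y)=K(y,x)=K(gx,gy),\qquad K(\lambda x,y)=K(x,\lambda y)\qquad(g\in G,\ \lambda\in\C),
\]
see \cite{Du2,dJ}. By \cite{R2}, for each $x\in\R^N$ there is a probability measure $\mu_x$ on the convex hull of $Gx$ such that
\begin{equation}\label{laplace}
K(x,y)=\int e^{\ip\xi y}\,d\mu_x(\xi).
\end{equation}
Recall also that $\ip x{gy}<\ip xy$ for $x,y\in\Ch$ and $g\ne e$. A vector $x\in\C^N$ is \emph{regular} if $\ip\alpha x\neq0$ for all $\alpha\in R$.

The space $\C^G$ carries the Hermitian norm $\|\cdot\|$ with orthonormal basis $(\varepsilon_g)$, and $G$ acts on it by $h\varepsilon_g=\varepsilon_{hg}$. For $B\subseteq G$, we denote by $1_B$ the coordinate projection onto $\C^B$. Fix $y$. By the definition of $K$, every branch of $\Phi(\zeta)=\prod_{\alpha\in R_+}\ip\alpha\zeta^{k(\alpha)}\,(K(\zeta,gy))_{g\in G}$ solves
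\begin{equation}\label{KZ}
\partial_\xi\Phi=\Bigl(\diag(\ip\xi{gy})_{g\in G}+\sum_{\alpha\in R_+}k(\alpha)\frac{\ip\alpha\xi}{\ip\alpha\zeta}\,\sigma_\alpha\Bigr)\Phi,\qquad\xi\in\C^N,
\end{equation}
on the set of regular $\zeta$. This system of Knizhnik--Zamolodchikov type is integrable, because the Dunkl operators commute; see \cite{Op}, and \cite{RJ} for its use in asymptotics. Thus its local solutions form a space of dimension $|G|$ and continue along every path of regular points. If $\Phi$ is a solution, so is $\zeta\mapsto h\Phi(h^{-1}\zeta)$ for each $h\in G$.

Given $x,y\in\C^N$, we put
\[
D_g=\ip x{gy},\qquad D=\diag(D_g),\qquad A=\sum_{\alpha\in R_+}k(\alpha)\sigma_\alpha .
\]
The matrix $A$ is symmetric, with nonnegative entries, zero diagonal and row sums $\gamma$. The vector $F(t)=(K(tx,gy))_{g\in G}$ satisfies
\begin{equation}\label{ray}
tF'=(tD+A-\gamma)F,\qquad F(0)=(1,\dots,1).
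\end{equation}
We give the edge $\{g,\sigma_\alpha g\}$ the \emph{weight} $k(\alpha)$ and the \emph{length} $|p_\alpha(g)|$, where
\[
p_\alpha(g)=\ip\alpha x\ip\alpha{gy}=D_g-D_{\sigma_\alpha g}.
\]

\begin{lemma}\label{degree}
Let $0\le 8a<b$. Call an edge short if its length is at most $a$, and long if its length is at least $b$. Suppose that $g$ and $h$ are joined by a short edge, and that every edge at $g$ or $h$ is short or long. Then the long edges at $g$ and the long edges at $h$ have the same total weight.
\end{lemma}

\begin{proof}
Let $h=\sigma_\alpha g$. For $\beta\in R$ put $\beta'=\sigma_\alpha\beta$. Then $k(\beta')=k(\beta)$, $p_{-\beta}=p_\beta$ and $p_\beta(h)=\ip\beta x\ip{\beta'}{gy}$. If $\beta'=\pm\beta$, then $|p_\beta(h)|=|p_\beta(g)|$. For the other roots it suffices to show that the pairs
\[
(u,v)=(p_\beta(g),p_{\beta'}(g)),\qquad(u',v')=(p_\beta(h),p_{\beta'}(h))
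\]
have the same number of long members. We have $uv=u'v'$ and $u+v-u'-v'=\ip\alpha\beta^2p_\alpha(g)$. Hence
\[
|u'-u|\,|u'-v|=|u'|\,|u'+v'-u-v|\le4a|u'| .
\]
If $u,v$ are short and $u'$ is long, this gives $(|u'|-a)^2\le4a|u'|$, which is false for $|u'|>8a$. If $u,v$ are long and $u'$ is short, it gives $(b-a)^2\le4a^2$, which is false as well. The same holds for $v'$, and with the two pairs interchanged. So one pair has two short members, or two long members, exactly when the other has.
\end{proof}

\section{The Dunkl kernel for real arguments}

Throughout this section let $x,y\in\Ch$, and put
\[
d_g=\ip x{y-gy},\qquad f_g(t)=e^{-t\ip xy}K(tx,gy)\quad(t\ge0).
\]
Then $d_e=0$, $d_g>0$ for $g\neq e$, and $d_{\sigma_\alpha}=p_\alpha(e)$. By \eqref{laplace} each $f_g$ is positive, nonincreasing and convex, and \eqref{ray} reads
\begin{equation}\label{realode}
tf_g'=-(\gamma+td_g)f_g+\sum_{\alpha\in R_+}k(\alpha)f_{\sigma_\alpha g}.
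\end{equation}
This equation is also the starting point of \cite{AT}. If $g\ne e$, there is $\alpha\in R_+$ with $\ip\alpha{gy}<0$, and then $d_{\sigma_\alpha g}<d_g$. Hence each $g$ is joined to $e$ by a \emph{descending path}, that is, one along which $d$ decreases. It has fewer than $|G|$ steps.

We first compare the components of $f$. The iteration in the proof is in the spirit of \cite{DH}.

\begin{lemma}\label{ratio}
We have $f_g(t)\asymp\Lambda_g(tx,y)f_e(t)$. In particular, $f_g(t)\lesssim f_e(t)/(1+td_g)$.
\end{lemma}

\begin{proof}
Monotonicity and convexity give $0\le-tf_g'(t)\le2f_g(t/2)$. So \eqref{realode} implies
\begin{align}
(1+td_g)f_g(t)&\gtrsim f_h(t)\qquad\text{for $h$ adjacent to $g$},\label{low}\\
(1+td_g)f_g(t)&\le C_1\max\{f_h(t/2):\ h\text{ equal or adjacent to }g\}.\label{up}
\end{align}
Applying \eqref{low} along a path from $g$ to $e$ proves the lower bound.

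By \eqref{realode} the function $t^\gamma f_e(t)$ increases, whence $f_e(t/2)\le2^\gamma f_e(t)$. Consider $q(t)=\max_gf_g(t)/f_e(t)$, and let $g$ attain this maximum. If $1+td_g\ge2^\gamma C_1$, then \eqref{up} gives $q(t)\le q(t/2)$. Otherwise $td$ is bounded along a descending path $g=g_0,\dots,g_m=e$. Then \eqref{low} gives $f_{g_{j+1}}(t)\gtrsim f_{g_j}(t)$, and so $q(t)\le C_2$. Thus $q(t)\le\max(C_2,q(t/2))$ for all $t$. As $q$ is continuous with $q(0)=1$, it follows that $q\lesssim1$.

Now iterate \eqref{up} $n=|G|^2$ times and use $\max_hf_h(2^{-n}t)\lesssim f_e(t)$. We obtain $g=g_0,\dots,g_{n-1}$, with consecutive terms equal or adjacent, such that
\[
f_g(t)\lesssim f_e(t)\prod_{j<n}(1+td_{g_j})^{-1}.
\]
The running minimum $\min_{i\le j}d_{g_i}$ takes at most $|G|$ values, so one of them is taken for at least $|G|$ consecutive indices. If $j_0$ is the first of these indices, the value is $d_{g_{j_0}}$, and the product is at most
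\[
(1+td_{g_{j_0}})^{-|G|}\prod_{j<j_0}(1+td_{g_j})^{-1}.
\]
Follow $g_0,\dots,g_{j_0}$, omitting stationary steps, and then take a descending path to $e$. This shows that the last expression is at most $\Lambda_g(tx,y)$.
\end{proof}

\begin{theorem}\label{thmreal}
For all $x,y\in\overline\Ch$ and $g\in G$,
\[
K(x,gy)\asymp\frac{e^{\ip xy}}{\prod_{\alpha\in R_+}(1+\ip\alpha x\ip\alpha y)^{k(\alpha)}}\ \Lambda_g(x,y).
\]
\end{theorem}

\begin{proof}
By continuity we may assume $x,y\in\Ch$. In view of Lemma \ref{ratio} we have to show that
\[
f_e(t)\asymp\omega(t):=\prod_{\alpha\in R_+}\max(1,td_{\sigma_\alpha})^{-k(\alpha)} .
\]
The points $1/d_g$, $g\neq e$, cut $[0,\infty)$ into at most $|G|$ intervals. It suffices to prove that $f_e/\omega$ varies by a bounded factor on each of them. On the first interval $\omega=1$. There the sum $s=\sum_gf_g\asymp f_e$ satisfies $0\ge s'=-\sum_gd_gf_g\ge-(\max_gd_g)s$, so that $f_e\asymp1$.

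Let $t_1<t_2\le\infty$ be the endpoints of one of the other intervals. If $t_2\le10t_1$, the claim is clear, because $f_e$ and $\omega$ are nonincreasing while $t^\gamma f_e$ and $t^\gamma\omega$ are nondecreasing. Let $t_2>10t_1$, and put $B=\{g:d_g\le1/t_2\}$. This set contains $e$ and is connected by descending paths, and $d_g\ge1/t_1$ outside $B$. Edges within $B$ have length at most $1/t_2$, and edges leaving $B$ have length at least $1/t_1-1/t_2>8/t_2$. By Lemma \ref{degree}, the total weight $\kappa$ of the edges which leave $B$ at a vertex $g\in B$ does not depend on $g$. Taking $g=e$, we see that $t^\kappa\omega(t)$ is constant on our interval.

Put $u=\sum_{g\in B}f_g\asymp f_e$. Summing \eqref{realode} over $B$ and using Lemma \ref{ratio}, we find
\[
tu'+\kappa u=-\sum_{g\in B}td_gf_g+\sum_{g\in B}\ \sum_{\alpha\in R_+:\,\sigma_\alpha g\notin B}k(\alpha)f_{\sigma_\alpha g}=O\Bigl(\frac t{t_2}+\frac{t_1}t\Bigr)u .
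\]
Since $\int_{t_1}^{t_2}(t/t_2+t_1/t)\,dt/t\le2$, the variation of $\log(t^\kappa u)$ on the interval is $O(1)$.
\end{proof}

As $\Lambda_g\le\Lambda_e=1$, averaging over $G$ settles the conjecture of Graczyk and Sawyer.

\begin{corollary}
The Bessel function $J(x,y)=|G|^{-1}\sum_gK(x,gy)$ satisfies $J(x,y)\asymp\Omega(x,y)$ for all $x,y\in\overline\Ch$.
\end{corollary}

\begin{examples}
(1) For a reflection, $\Lambda_{\sigma_\alpha}(x,y)=(1+\ip\alpha x\ip\alpha y)^{-1}$.

(2) In a dihedral group every rotation is adjacent to every reflection. For a rotation $g\neq e$ we therefore have
\[
\Lambda_g(x,y)=(1+\ip x{y-gy})^{-1}\max_{\alpha\in R_+}(1+\ip\alpha x\ip\alpha y)^{-1}.
\]
Together with (1), this is an equivalent form of the theorem of \cite{AT}.
\end{examples}

\section{Formal projections}

Call a pair $(x,y)\in\C^N\times\C^N$ \emph{generic} if the numbers $D_g$ are distinct. In this case the system
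\begin{equation}\label{radial}
zY'=(zD+A)Y
\end{equation}
has a unique formal solution $\widehat U(z)e^{zD}$ with $\widehat U=\sum_{n\ge0}U_nz^{-n}$ and $U_0=I$. Indeed, the condition is $-nU_n=[D,U_{n+1}]+AU_n$ for $n\geq0$. This equation determines the off-diagonal part of $U_{n+1}$, and since $A$ has zero diagonal, the next equation determines the diagonal part. For $B\subseteq G$ define
\[
\widehat P_B=\widehat U\,1_B\,\widehat U^{-1}=\sum_{n\ge0}P_{B,n}\,z^{-n}.
\]
The entries of $P_{B,n}$ are polynomials in the values of $k$ and in the $(D_g-D_h)^{-1}$, $g\ne h$. The map $B\mapsto\widehat P_B$ is additive, $\widehat P_G=I$, and
\begin{equation}\label{rec}
P_{B,0}=1_B,\qquad\widehat P_B^{\,2}=\widehat P_B,\qquad-nP_{B,n}=[D,P_{B,n+1}]+[A,P_{B,n}].
\end{equation}
For $\emptyset\ne B\ne G$, let $\ell(B)$ be the smallest length of an edge leaving $B$. We shall bound $P_{B,n}$ in terms of $\ell(B)$ alone, although $|D_g-D_h|$ may be much smaller for non-adjacent $g\in B$, $h\notin B$. The reason is that certain Stokes multipliers of \eqref{radial} vanish. A link between such vanishing and regularity at coalescing eigenvalues is known from the work of Cotti, Dubrovin and Guzzetti \cite{CDG}; we give a direct quantitative argument.

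For regular $\eta\in\R^N$ let $\mathcal T(\eta)$ be the set of regular $\zeta\in\C^N$ such that $\re\zeta$ lies in the closed chamber containing $\eta$. This set is star-shaped about $\eta$, so solutions of \eqref{KZ} continue uniquely along it. It contains all the \emph{imaginary chambers} $ig\Ch$, $g\in G$. Put $r(\zeta)=\min_{\alpha\in R}|\ip\alpha\zeta|$.

\begin{lemma}\label{jost}
Let $y\in\R^N$ be regular. There are solutions $\Psi_g$ of \eqref{KZ} on $\mathcal T(-gy)$, $g\in G$, such that $\Psi_{hg}(\zeta)=h\Psi_g(h^{-1}\zeta)$ and
\[
e^{-\ip\zeta{gy}}\Psi_g(\zeta)\to\varepsilon_g\qquad\text{as }r(\zeta)\to\infty,\ \zeta\in\mathcal T(-gy).
\]
\end{lemma}

\begin{proof}
It suffices to construct $\Psi_e$. Constants in this proof may depend on $y$. Let $\zeta\in\mathcal T(-y)$ and $r=r(\zeta)$. Then $|\ip\alpha{\zeta-sy}|\gtrsim r+s$ for $s\ge0$. For $\psi(s)=e^{-\ip{\zeta-sy}y}\Phi(\zeta-sy)$, system \eqref{KZ} becomes
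\[
\psi_g'=b_g\psi_g+(V\psi)_g,\qquad b_g=\ip y{y-gy},
\]
where $V(s)$ has zero diagonal and $V(s)=O(1/(r+s))$. Here $b_e=0$, and $b_g>0$ for $g\ne e$. A bounded solution must satisfy
\[
\psi_g(s)=-\int_s^\infty e^{-b_g(u-s)}(V\psi)_g(u)\,du=O\Bigl(\frac{\sup\|\psi\|}{r+s}\Bigr)\qquad(g\ne e).
\]
Then $(V\psi)_e=O((r+s)^{-2}\sup\|\psi\|)$, and $\psi_e(s)=\psi_e(\infty)-\int_s^\infty(V\psi)_e\,du$. Inserting the first formula into the second, we obtain an equivalent fixed point equation for $\psi$, whose linear part has norm $O(1/r)$ on bounded functions. So for large $r$ there is exactly one solution $\Phi$ on $\mathcal T(-y)$ with $\psi(\infty)=\varepsilon_e$, and it satisfies $\psi(0)=\varepsilon_e+O(1/r)$.

This solution does not depend on $\zeta$. Indeed, the transport matrix of \eqref{KZ} along the segment from $\zeta-sy$ to $\zeta'-sy$ tends to $\diag(e^{\ip{\zeta'-\zeta}{gy}})$ as $s\to\infty$.
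\end{proof}

On each imaginary chamber the $\Psi_g$ form a basis of solutions. Now let $(x,y)$ be real and generic. Denote by $Y_\pm$ the solution of \eqref{radial} on $\{z\ne0:\pm\im z\ge0\}$ whose columns on the imaginary half-axis are the $\Psi_g(zx)$. For $z>0$ we have $Y_+=Y_-S$ with a constant matrix $S$.

\begin{lemma}\label{stokes}
Let $\gamma<1/2$. If $S_{hg}\neq0$ and $h\ne g$, then there is a path from $g$ to $h$ along which $D$ decreases.
\end{lemma}

\begin{proof}
The matrix $S$ describes, in the bases $(\Psi_g)$, the continuation within $\mathcal T(x)$ from the imaginary chamber of $ix$ to that of $-ix$. Since $\mathcal T(x)$ is simply connected, $S$ is a product of such matrices for pairs of adjacent imaginary chambers. The asserted property is preserved under products. So let $\tau$ be the continuation within $\mathcal T(x)$ between two adjacent imaginary chambers. Let $\zeta_0\in i\beta^\perp$ be a point of their common wall which lies on no other reflecting hyperplane, and write $\sigma=\sigma_\beta$.

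For any $\eta$, the continuation within $\mathcal T(\eta)$ can be carried out near $\zeta_0$. It passes the hyperplane $\ip\beta\zeta=0$ on the side where $\re\ip\beta\zeta$ has the sign of $\ip\beta\eta$, and thus depends on this sign only. Consider a pair $g$, $h=\sigma g$ with $D_h<D_g$. Then $p_\beta(h)<0$, so $\ip\beta x$ and $\ip\beta{-hy}$ have the same sign. Therefore $\tau\Psi_h=\Psi_h$. It remains to show that $\tau\Psi_g$ lies in the span of $\Psi_g$ and $\Psi_h$.

Let $\Theta$ be $\tau$ followed by the symmetry $\Phi\mapsto\sigma\Phi(\sigma\,\cdot)$. It acts on the solutions on the first chamber, and $\Theta\Psi_h=\Psi_g$. We claim that $\Theta$ satisfies a quadratic equation. This is the familiar Hecke relation (cf.\ \cite{Op}), and it is checked as follows. On the line $\zeta_0+u\beta$, system \eqref{KZ} reads $d\Phi/du=(k(\beta)\sigma/u+H(u))\Phi$, with $H$ holomorphic at $0$. As $0<2k(\beta)<1$, there is a unique fundamental solution $X(u)u^{k(\beta)\sigma}$ with $X$ holomorphic at $0$ and $X(0)=I$. Symmetry and uniqueness give $\sigma X(-u)\sigma=X(u)$. With respect to this fundamental solution, $\Theta$ has the matrix $\sigma e^{\pm i\pi k(\beta)\sigma}$. It is a linear combination of $I$ and the involution $\sigma$, which proves the claim.

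Hence $\Theta\Psi_g=\Theta^2\Psi_h$ lies in the span of $\Psi_g$ and $\Psi_h$. Applying the symmetry again gives the same for $\tau\Psi_g$.
\end{proof}

\begin{proposition}\label{key}
Let $\emptyset\ne B\ne G$ and $n\ge0$. Then $P_{B,n}$ extends holomorphically to all pairs of regular $x,y\in\C^N$, and
\begin{equation}\label{keybound}
\|P_{B,n}\|\le C_n\,\ell(B)^{-n},
\end{equation}
where $C_n$ depends only on $n$, $R$ and $k$.
\end{proposition}

\begin{proof}
Write $P_n=P_{B,n}$ and $\ell=\ell(B)$, and let $|\cdot|$ denote the largest modulus of a matrix entry. In steps (1) and (2) we assume that $(x,y)$ is real and generic and that $\gamma\le1/8$.

(1) We first show that
\begin{equation}\label{gevrey}
\sup_{n\ge1}\ \ell^{\,n}|P_n|/(n-1)!<\infty .
\end{equation}
Constants in this step may depend on $x$ and $y$. Since $D$ has distinct eigenvalues, in each closed sector of opening less than $\pi$ there is a solution $Y$ of \eqref{radial} such that $Ye^{-zD}$ has the asymptotic expansion $\widehat U$ at infinity \cite[Theorem 12.3]{Wa}. On an imaginary half-axis $e^{zD}$ is unitary, so there is only one solution with $Ye^{-zD}\to I$ there. Using the four quadrants and Lemma \ref{jost}, we conclude that $U_\pm=Y_\pm e^{-zD}$ has the expansion $\widehat U$ uniformly in its closed half-plane. Hence $P^\pm=U_\pm1_BU_\pm^{-1}$ has the expansion $\widehat P_B$. For $z>0$,
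\[
P^+-P^-=U_-\,e^{zD}\,[S,1_B]\,e^{-zD}\,U_+^{-1}.
\]
If the entry $(h,g)$ of $[S,1_B]$ is nonzero, the path from Lemma \ref{stokes} contains an edge between $B$ and its complement, so $D_g-D_h\ge\ell$. Thus $P^+-P^-=O(e^{-\ell|z|})$ for $z\ge1$. Replacing $(x,z)$ by $(-x,-z)$ gives the same bound for $z\le-1$. Let $P=P^\pm$ in the respective half-planes. Then
\[
P_n=\lim_{r\to\infty}\frac1{2\pi i}\oint_{|z|=r}z^{n-1}P(z)\,dz .
\]
Cauchy's theorem in the two halves of the annulus $1\le|z|\le r$ gives $|P_n|\le C+C\int_1^\infty t^{n-1}e^{-\ell t}dt$ with $C$ independent of $n$. This implies \eqref{gevrey}.

(2) We now make this bound uniform. Among the numbers $16^{-j}\ell$, $0\le j\le|G|^2$, choose $\rho$ such that no $|D_g-D_h|$ lies in $(\rho/4,4\rho)$. Put $a_n=\rho^n|P_n|/(n-1)!$ and $a=\sup_{n\ge1}a_n$. By \eqref{gevrey}, $a$ is finite. Note that $|[A,P_n]|\le2\gamma|P_n|\le|P_n|/4$. If $|D_g-D_h|\le\rho/4$, we read the recursion \eqref{rec} backwards and obtain
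\[
\frac{\rho^n|(P_n)_{gh}|}{(n-1)!}\le\frac{a_{n+1}}4+\frac{a_n}{4n}\le\frac a2\qquad(n\ge1).
\]
If $|D_g-D_h|\ge4\rho$, we read it forwards and obtain $\rho|(P_1)_{gh}|\le1/16$ and
\[
\frac{\rho^n|(P_n)_{gh}|}{(n-1)!}\le\frac{n-1+1/4}{4(n-1)}\,a_{n-1}\le\frac a2\qquad(n\ge2).
\]
So $a\le\max(a/2,1/16)$, and hence $a\le1/16$. This proves \eqref{keybound}, with a constant that does not depend on $k$ in the range $\gamma\le1/8$.

(3) For fixed $(x,y)$, the entries of $\ell^nP_n$ are polynomials in the values of $k$, of degree bounded in terms of $n$. By (2) they are uniformly bounded on $\{k>0:\gamma\le1/8\}$, which has nonempty interior. So their coefficients are uniformly bounded. Thus \eqref{keybound} holds for every $k$ and all real generic pairs.

(4) Each entry of $P_n$ is a rational function of $(x,y)$. Its reduced denominator is a product of irreducible factors of the forms $\ip x{(g-h)y}$. If $g-h$ has rank one, then $gh^{-1}$ is a reflection $\sigma_\alpha$, and the form is $-\ip\alpha x\ip\alpha{hy}$. If the rank is larger, the form is irreducible, and its real zeros are Zariski dense in its complex zero set. If it divided the reduced denominator, it would therefore have a real zero, with $x$ and $y$ regular, at which the numerator does not vanish. This contradicts (3). Hence
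\[
P_n=X(x,y)\big/\bigl(\pi(x)\pi(y)\bigr)^\nu,\qquad\pi(x)=\prod_{\alpha\in R_+}\ip\alpha x,
\]
with a polynomial matrix $X$ and an integer $\nu\geq0$. By continuity, \eqref{keybound} holds for all real regular $x,y$.

(5) Let $x,y\in\C^N$ be regular, and put $x_u=\re x+u\im x$, $y_u=\re y+u\im y$. For $c\in\C\setminus\{0\}$ and small $\epsilon$, the set of $u\in[0,1]$ with $|\re c+u\im c|<\epsilon|c|$ is an interval of length $O(\epsilon)$. So there is an interval $J\subseteq[0,1]$ of length $\gtrsim1$ on which $|\ip\alpha{x_u}|\asymp|\ip\alpha x|$ and $|\ip\alpha{y_u}|\asymp|\ip\alpha y|$ for all $\alpha\in R$. For $u\in J$, the edge lengths for $(x_u,y_u)$ are comparable to those for $(x,y)$, and (4) gives
\[
\|X(x_u,y_u)\|\le C_n'\,|\pi(x)\pi(y)|^\nu\,\ell^{-n}.
\]
Since $X(x_u,y_u)$ is a polynomial of bounded degree in $u$, the same holds at $u=i$ with a larger constant. This is \eqref{keybound}.
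\end{proof}

\section{The Dunkl kernel for complex arguments}

\begin{proposition}\label{upper}
For all $x,y\in\C^N$ we have $\max_g|K(x,gy)|\lesssim\max_g\Omega(x,gy)$.
\end{proposition}

\begin{proof}
We may assume that $x,y$ are regular, and have to estimate the solution $F$ of \eqref{ray} at $t=1$. Put $\omega_g(t)=\prod_{\alpha\in R_+}\max(1,t|p_\alpha(g)|)^{-k(\alpha)}$. Then $\Omega(x,gy)\asymp e^{\re D_g}\omega_g(1)$ and
\begin{equation}\label{doubling}
(s/t)^\gamma\omega_g(s)\le\omega_g(t)\le\omega_g(s)\qquad(0<s\le t).
\end{equation}

(1) \emph{Blocks.} Let $t_1<\dots<t_m$ be the reciprocals of the distinct edge lengths, and put $t_0=0$, $t_{m+1}=\infty$. Note that $m\le|G||R_+|$. A \emph{block of level} $j$, $0\le j\le m$, is a connected component of the graph on $G$ formed by the edges of length at most $1/t_{j+1}$. A block is always considered together with its level. The only block of level $0$ is $G$, and each block of level $j<m$ is a disjoint union of blocks of level $j+1$.

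Let $B$ be a block of level $j\ge1$. All edges leaving $B$ have length at least $1/t_j$. On $[t_j,t_{j+1}]$ the function $\omega_g$ is a constant multiple of $t^{-\kappa_j(g)}$, where $\kappa_j(g)$ is the total weight of the edges at $g$ of length at least $1/t_j$. Call the level $j$ \emph{wide} if $t_{j+1}>8|G|t_j$. In this case $\kappa_j$ is constant on $B$ by Lemma \ref{degree}. Moreover $|D_g-D_h|\le|G|/t_{j+1}<1/t_j$ for $g,h\in B$, so the edges counted by $\kappa_j$ are exactly those which leave $B$. The symmetric nonnegative matrix $A_B=1_BA1_B$ on $\C^B$ then has row sums $\gamma-\kappa_j$, whence $A_B-\gamma\le-\kappa_j$. If $j$ is not wide, we still have $A_B-\gamma\le0$, and each $\omega_g$ varies by a bounded factor on $[t_j,t_{j+1}]$. Applying these remarks to all levels up to $j$, we obtain
\begin{equation}\label{same}
\omega_g(t)\asymp\omega_h(t)\quad\text{for }t\le t_{j+1},\text{ if $g,h$ lie in one block of level }j .
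\end{equation}

Fix $g\in G$, write $\omega=\omega_g$, and let $B_j$ be the block of level $j$ containing $g$. Put
\[
\lambda_j=\max_{h\in B_j}\re D_h,\qquad W_j(t)=e^{t\lambda_j}\omega(\min(t,t_{j+1})).
\]
Let $j\ge1$ and $B=B_j$. By differentiating $\|v\|^2$ we see that each solution $v$ of $tv'=(tD+A_B-\gamma)v$ in $\C^B$ satisfies
\begin{equation}\label{prop}
\|v(t)\|/W_j(t)\lesssim\|v(s)\|/W_j(s)\qquad(t_j\le s\le t).
\end{equation}

(2) \emph{Approximate projections.} Fix an integer $n\ge2\gamma+1$, and put $Q_B(t)=\sum_{\nu\le n}P_{B,\nu}t^{-\nu}$. Thus $Q_G=I$. The identities \eqref{rec} persist at regular pairs by continuity. They give $tQ_B'-[tD+A,Q_B]=-(nP_{B,n}+[A,P_{B,n}])t^{-n}$. By Proposition \ref{key}, for $B$ of level $j\ge1$ and $t\ge t_j$,
\begin{equation}\label{Q}
\|Q_B-1_B\|\lesssim\frac{t_j}t,\qquad\|Q_B^2-Q_B\|+\|tQ_B'-[tD+A,Q_B]\|\lesssim\Bigl(\frac{t_j}t\Bigr)^n .
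\end{equation}
Define $F_0=F$ and $F_j=Q_{B_j}F_{j-1}$, and put
\[
E_j(t)=\sum_{i=1}^j\Bigl(\frac{t_i}t\Bigr)^n\|F_{i-1}(t)\|,\qquad Z_i(t)=\Bigl(\frac{t_i}t\Bigr)^\gamma\omega(t_i)\,e^{t\lambda_{i-1}} .
\]
From \eqref{ray} and \eqref{Q} it follows by induction that
\begin{equation}\label{approx}
\|tF_j'-(tD+A-\gamma)F_j\|\lesssim E_j(t)\qquad(t\ge t_j).
\end{equation}

(3) \emph{The induction.} We claim that for $t\ge t_j$, $t>0$,
\begin{equation}\label{claim}
E_j(t)\lesssim\Bigl(\frac{t_j}t\Bigr)^{\gamma+1}\sum_{i=1}^jZ_i(t),\qquad\|F_j(t)\|\lesssim W_j(t)+\sum_{i=1}^jZ_i(t).
\end{equation}
For $j=0$ this says $\|F(t)\|\lesssim e^{t\lambda_0}$, which follows from \eqref{ray} and $A-\gamma\le0$. Let $j\ge1$, and assume the claim for all smaller indices. Since $Z_i(t)=(t_i/t)^\gamma W_{i-1}(t)$ for $t\ge t_i$ and $n\ge2\gamma+1$, the bound for $E_j$ follows at once.

Write $B=B_j$ and $v=1_BF_j$. We have $F_j-v=(Q_B-1_B)F_j+(Q_B-Q_B^2)F_{j-1}$. This implies
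\begin{equation}\label{conc}
\|F_j-v\|\lesssim(t_j/t)\|v\|+E_j\qquad(t\ge t_j).
\end{equation}
Indeed, for large $t/t_j$ the term $(t_j/t)\|F_j-v\|$ is absorbed on the left, and for bounded $t/t_j$ we have $\|F_j\|\lesssim\|F_{j-1}\|\lesssim E_j$. By \eqref{approx} and \eqref{conc},
\[
\|tv'-(tD+A_B-\gamma)v\|\lesssim(t_j/t)\|v\|+E_j .
\]
Since $\int_{t_j}^\infty t_js^{-2}ds=1$, variation of constants, \eqref{prop} and Gronwall's lemma give
\[
\frac{\|v(t)\|}{W_j(t)}\lesssim\frac{\|v(t_j)\|}{W_j(t_j)}+\int_{t_j}^t\frac{E_j(s)}{W_j(s)}\frac{ds}s\lesssim\frac1{\omega(t_j)}\sum_{i=1}^j\ \sup_{t_j\le s\le t}e^{-s\lambda_j}Z_i(s).
\]
In the last step we used $\|v(t_j)\|\lesssim E_j(t_j)$, the bound for $E_j$, and $W_j(s)\ge e^{s\lambda_j}\omega(t_j)(t_j/s)^\gamma$.

For $\theta\ge0$ and $t_j\le s\le t$ one has $s^{-\gamma}e^{s\theta}\le e^\gamma t_j^{-\gamma}+t^{-\gamma}e^{t\theta}$, because either $s\theta\le\gamma$, or the left side increases on $[s,t]$. With $\theta=\lambda_{i-1}-\lambda_j$ and \eqref{doubling}, this yields
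\[
e^{-s\lambda_j}Z_i(s)\le e^\gamma\omega(t_j)+e^{-t\lambda_j}Z_i(t).
\]
As $W_j(t)\le e^{t\lambda_j}\omega(t_j)$, we obtain $\|v\|\lesssim W_j+\sum_{i\le j}Z_i$. Together with \eqref{conc}, this proves \eqref{claim}.

(4) \emph{Summation.} Let $M=\max_h\Omega(x,hy)$, and choose $j$ with $t_j\le1<t_{j+1}$. By \eqref{same}, $W_j(1)\lesssim M$. For $1\le i\le j$ take $h\in B_{i-1}$ with $\re D_h=\lambda_{i-1}$. Then \eqref{same} and \eqref{doubling} give $Z_i(1)\lesssim e^{\re D_h}\omega_h(1)\lesssim M$. Hence
\[
\|F_j(1)\|+E_j(1)\lesssim M
\]
for every choice of $g$. The function $F_i$ depends only on the block $B=B_i$; call it $F_B$. Let $i<j$, and let $B'$ run through the blocks of level $i+1$ in $B$. By additivity,
\[
F_B-\sum_{B'}F_{B'}=(I-Q_B)F_B .
\]
The right side vanishes for $i=0$. For $i\ge1$ it equals $(Q_B-Q_B^2)F_{i-1}$, which is $O(E_j(1))$ at $t=1$. So $F(1)$ differs by $O(M)$ from the sum of the $F_B(1)$ over all blocks of level $j$. Therefore $\|F(1)\|\lesssim M$.
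\end{proof}

For the lower bound we move $x$ to infinity in a direction close to $\bar y$. In such a direction the component $g=e$ dominates.

\begin{proposition}\label{lower}
For all $x,y\in\C^N$ we have $\max_g|K(x,gy)|\gtrsim\Omega(x,y)$.
\end{proposition}

\begin{proof}
(1) \emph{A differential inequality.} The elements of $G$ are unitary on $\C^N$, and their finitely many eigenvalues $\lambda\ne1$ satisfy $\re(1-\lambda)>0$. Decomposing $y$ into eigenvectors, we find $\theta_0\in(0,1)$, depending only on $G$, such that
\[
b_g:=\re\bigl(e^{i\theta}\ip{\bar y}{y-gy}\bigr)\gtrsim|y-gy|^2\qquad(|\theta|\le\theta_0,\ g\in G).
\]
Let $y$ be regular and $a_\alpha=|\ip\alpha y|^2$. Since $|y-gy|+|y-\sigma_\alpha gy|\ge|y-\sigma_\alpha y|$, we have
\begin{equation}\label{pair}
b_g+b_{\sigma_\alpha g}\gtrsim a_\alpha .
\end{equation}
For $s\geq0$ put $x_s=x+se^{i\theta}\bar y$ and $q_\alpha(s)=\ip\alpha{x_s}\ip\alpha y=q_\alpha(0)+se^{i\theta}a_\alpha$. On an interval where no $q_\alpha$ vanishes, define
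\[
\phi(s)=e^{-\ip{x_s}y}\prod_{\alpha\in R_+}q_\alpha(s)^{k(\alpha)}\,\bigl(K(x_s,gy)\bigr)_{g\in G}.
\]
The moduli of its components do not depend on the choice of branches. By \eqref{KZ},
\begin{equation}\label{phi}
\phi'=-e^{i\theta}\diag(\ip{\bar y}{y-gy})\,\phi+\sum_{\alpha\in R_+}k(\alpha)\frac{q_\alpha'}{q_\alpha}\,\sigma_\alpha\phi .
\end{equation}
Let $r_\alpha=(\log|q_\alpha|)'$, $\mathcal B=\sum_gb_g|\phi_g|^2$ and $I_\alpha=\sum_g\phi_{\sigma_\alpha g}\overline{\phi_g}$. As $I_\alpha$ is real, we have
\[
\tfrac12(\|\phi\|^2)'=-\mathcal B+\sum_{\alpha\in R_+}k(\alpha)r_\alpha I_\alpha .
\]
Here $|I_\alpha|\le\|\phi\|^2$, and by \eqref{pair} also $|I_\alpha|\lesssim\|\phi\|(\mathcal B/a_\alpha)^{1/2}$. The second bound gives $k(\alpha)|r_\alpha I_\alpha|\le\mathcal B/|R_+|+Cr_\alpha^2a_\alpha^{-1}\|\phi\|^2$. Therefore
\begin{equation}\label{energy}
\tfrac12(\|\phi\|^2)'\le\|\phi\|^2\sum_{\alpha\in R_+}\min\bigl(k(\alpha)|r_\alpha|,\ Cr_\alpha^2/a_\alpha\bigr).
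\end{equation}

(2) \emph{The limit at infinity.} We show that $L=\lim_{s\to\infty}|\phi_e(s)|$ exists and is a positive number independent of $(x,y,\theta)$. The estimates in this step are locally uniform in these parameters. For large $s$ we have $q_\alpha'/q_\alpha=O(1/s)$, so $\phi$ is bounded by \eqref{energy}. For $g\ne e$ we have $b_g>0$, and \eqref{phi} then gives $\phi_g=O(1/s)$. The defining equations of $K$, applied in both variables, show that
\[
d\phi_e=\sum_{\alpha\in R_+}k(\alpha)\,\phi_{\sigma_\alpha}\,\frac{dq_\alpha}{q_\alpha},
\]
where $d$ is the total differential in $(s,x,y,\theta)$. So $\partial_s\phi_e=O(s^{-2})$, and the derivatives of $\phi_e$ with respect to the parameters are $O(1/s)$. Hence $L$ exists and is locally constant. The regular set in $\C^N$ is connected, so $L$ is constant. Taking $x=0$, $y\in\Ch$ and $\theta=0$, we get $L>0$ from Theorem \ref{thmreal}.

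(3) \emph{Integration.} By continuity we may assume that $x$ is regular too. Choose $|\theta|\le\theta_0$ such that $e^{i\theta}$ makes an angle of at least $\theta_0/|R|$ with each $-q_\alpha(0)$. Then $|q_\alpha(s)|\asymp|q_\alpha(0)|+sa_\alpha$ for all $s\ge0$. In particular $|r_\alpha|\lesssim1/s$, so that
\[
\int_{1/a_\alpha}^\infty r_\alpha^2\,a_\alpha^{-1}\,ds\lesssim1 .
\]
On $[0,1/a_\alpha]$ the function $|q_\alpha|$ is convex, its minimum is $\gtrsim|q_\alpha(0)|$, and its final value is at most $1+|q_\alpha(0)|$. Hence
\[
\int_0^{1/a_\alpha}|r_\alpha|\,ds\le\log\frac{1+|q_\alpha(0)|}{|q_\alpha(0)|}+O(1).
\]
Integrating \eqref{energy} over $[0,\infty)$, we arrive at
\[
L\lesssim\|\phi(0)\|\prod_{\alpha\in R_+}\Bigl(\frac{1+|q_\alpha(0)|}{|q_\alpha(0)|}\Bigr)^{k(\alpha)}=\frac{\|(K(x,gy))_{g\in G}\|}{\Omega(x,y)} .\qedhere
\]
\end{proof}

\begin{theorem}\label{thmcomplex}
Let $k\ge0$. For all $x,y\in\C^N$,
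\[
\max_{g\in G}|K(x,gy)|\ \asymp\ \max_{g\in G}\ \frac{e^{\re\ip x{gy}}}{\prod_{\alpha\in R_+}\bigl(1+|\ip\alpha x\ip\alpha{gy}|\bigr)^{k(\alpha)}}\,.
\]
\end{theorem}

\begin{proof}
For $k>0$, combine Proposition \ref{upper} with Proposition \ref{lower}, applied to each pair $(x,gy)$. The case $k=0$ is trivial. In the remaining case, let $G'$ be the group generated by the $\sigma_\alpha$ with $k(\alpha)>0$. It has the same functions $K$ and $\Omega$ as $G$. Apply the result for $G'$ to the pairs $(x,hy)$, and take the maximum over $h\in G$.
\end{proof}

\section{The heat kernel for Dunkl operators}

Since $\Gamma_k(hx,hy,t)=\Gamma_k(x,y,t)$ for $h\in G$, the following theorem describes the heat kernel at all points and all positive times.

\begin{theorem}
Let $k>0$. For all $x,y\in\overline\Ch$, $g\in G$ and $t>0$,
\[
\Gamma_k(x,gy,t)\asymp\frac{e^{-|x-y|^2/4t}}{t^{N/2}\prod_{\alpha\in R_+}(t+\ip\alpha x\ip\alpha y)^{k(\alpha)}}\ \max\ \prod_{j=0}^{m-1}\frac t{t+\ip x{y-g_jy}}\,,
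\]
where the maximum runs over all paths $g=g_0,\dots,g_m=e$ in $G$.
\end{theorem}

\begin{proof}
Insert Theorem \ref{thmreal}, for the pair $(x/2t,y)$, into \eqref{heat}.
\end{proof}

Formula \eqref{heat} also defines $\Gamma_k$ for complex $t\ne0$ with $\re t\ge0$. On the imaginary axis it gives the kernel of the Schr\"odinger group of $\Delta_k$.

\begin{theorem}
Let $k\geq0$. For all $x,y\in\R^N$ and all $t\ne0$ with $\re t\ge0$,
\[
\max_{g\in G}|\Gamma_k(x,gy,t)|\asymp\max_{g\in G}\ \frac{\bigl|e^{-|x-gy|^2/4t}\bigr|}{|t|^{N/2}\prod_{\alpha\in R_+}\bigl(|t|+|\ip\alpha x\ip\alpha{gy}|\bigr)^{k(\alpha)}}\,.
\]
\end{theorem}

\begin{proof}
Insert Theorem \ref{thmcomplex}, for the pair $(x/2t,y)$, into \eqref{heat}.
\end{proof}

\begin{remark}
Omitting $|t|$ in the last product gives the dispersive bound
\[
\sqrt{w_k(x)w_k(y)}\ |\Gamma_k(x,y,t)|\lesssim|t|^{-N/2}\qquad(\re t\ge0,\ t\neq0);
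\]
compare the weighted estimates in \cite{La,CLWW}. By the Mehler formula \cite[Theorem 3.12]{R1}, the Mehler kernel of the generalized Hermite polynomials is an explicit multiple of $K(2rx/(1-r^2),y)$. Theorem \ref{thmreal} therefore determines its size for $-1<r<1$, and Theorem \ref{thmcomplex} determines the maximum of its modulus over each orbit $Gy$ for all complex $|r|<1$.
\end{remark}

\begin{thebibliography}{ABDH}\itemsep=0pt

\bibitem[ABDH]{ABDH} J.-Ph. Anker, N. Ben Salem, J. Dziuba\'nski, N. Hamda, The Hardy space $H^1$ in the rational Dunkl setting. Constr. Approx. 42 (2015), 93--128.

\bibitem[AT]{AT} J.-Ph. Anker, B. Trojan, Optimal bounds for the Dunkl kernel in the dihedral case. arXiv:2310.14830.

\bibitem[CLWW]{CLWW} D.-C. Chang, J. Li, C. Wen, L. Wu, Non-radial Dunkl multipliers at the $L^2$-Sobolev threshold. arXiv:2609.14298.

\bibitem[CDG]{CDG} G. Cotti, B. Dubrovin, D. Guzzetti, Isomonodromy deformations at an irregular singularity with coalescing eigenvalues. Duke Math. J. 168 (2019), 967--1108.

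\bibitem[Du1]{Du1} C. F. Dunkl, Differential-difference operators associated to reflection groups. Trans. Amer. Math. Soc. 311 (1989), 167--183.

\bibitem[Du2]{Du2} C. F. Dunkl, Integral kernels with reflection group invariance. Canad. J. Math. 43 (1991), 1213--1227.

\bibitem[DH]{DH} J. Dziuba\'nski, A. Hejna, Upper and lower bounds for Dunkl heat kernel. arXiv:2111.03513.

\bibitem[GS1]{GS1} P. Graczyk, P. Sawyer, Sharp estimates for $W$-invariant Dunkl and heat kernels in the $A_n$ case. arXiv:2111.13529.

\bibitem[GS2]{GS2} P. Graczyk, P. Sawyer, A formula and sharp estimates for the Dunkl kernel for the root system $A_2$. J. Lie Theory 34 (2024), 577--594.

\bibitem[dJ]{dJ} M. F. E. de Jeu, The Dunkl transform. Invent. Math. 113 (1993), 147--162.

\bibitem[La]{La} L. Langen, Uniform bounds on the Dunkl kernel. arXiv:2607.02176.

\bibitem[LZ]{LZ} X. Li, Y. Zhang, Rootwise estimates for Weyl alternants. arXiv:2609.32214.

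\bibitem[Op]{Op} E. M. Opdam, Dunkl operators, Bessel functions and the discriminant of a finite Coxeter group. Compositio Math. 85 (1993), 333--373.

\bibitem[R1]{R1} M. R\"osler, Generalized Hermite polynomials and the heat equation for Dunkl operators. Comm. Math. Phys. 192 (1998), 519--542.

\bibitem[R2]{R2} M. R\"osler, Positivity of Dunkl's intertwining operator. Duke Math. J. 98 (1999), 445--463.

\bibitem[RJ]{RJ} M. R\"osler, M. de Jeu, Asymptotic analysis for the Dunkl kernel. J. Approx. Theory 119 (2002), 110--126.

\bibitem[Wa]{Wa} W. Wasow, Asymptotic Expansions for Ordinary Differential Equations. Interscience, New York, 1965.

\end{thebibliography}
\end{document}
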